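\documentclass[12pt,a4paper]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage[english]{babel}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\T{{\mathbb T}}
\def\hR{{\mathfrak R}}
\def\cG{{\mathcal G}}
\def\cA{{\mathcal A}}
\def\cH{{\mathcal H}}
\def\e{\varepsilon}
\def\G{\Gamma}
\def\La{\Lambda}
\def\supp{\operatorname{supp}}
\def\rk{\operatorname{rk}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{Th}{Theorem}
\newtheorem*{ThL}{Theorem LO}
\newtheorem*{ThS}{Theorem S}
\newtheorem*{de}{Definition}
\newtheorem{Cor}{Corollary}
\newtheorem{Pro}{Proposition}

\begin{document}

\title{Porous spectra and Lagarias' conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle {\small
\begin{quote}
\noindent{\bf Abstract.}
We show that the rigidity in Lagarias' conjecture comes from the gaps of the spectrum and does not require its discreteness. Let $\mu$ be a complex measure on $\R^p$ whose support has bounded density. If the Fourier transform of $\mu$ vanishes on a relatively dense family of equal balls, then the support is covered by finitely many sets of bounded density, each having a period. If such balls are relatively dense along all lines, then it is covered by finitely many shifts of full-rank lattices. The masses need not be positive or bounded below, and the Fourier transform need not be a measure.

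In particular, the form of the conjecture that allows several lattices holds in every dimension, and it remains true when the Bragg peaks are replaced by separated spots of finite size.
\medskip
\end{quote}
}

\bigskip

Throughout the paper
$$
\mu=\sum_{\lambda\in\La}\mu(\lambda)\delta_\lambda,\qquad \mu(\lambda)\in\C\setminus\{0\},
$$
is a slowly increasing measure on $\R^p$. This means that its variation in the open ball $B(0,R)$ grows at most as a power of $R$. We put $\mu(x)=0$ for $x\notin\La$. With
$$
\hat f(y)=\int_{\R^p}f(x)e^{-2\pi i\ip xy}dx,
$$
the formula $\hat\mu(f)=\mu(\hat f)$ defines a tempered distribution. Its closed support is called the {\it spectrum} of $\mu$. A set has {\it bounded density} if the number of its points in a unit ball is bounded uniformly in the position of the ball. Every uniformly discrete set has this property.

By Poisson's formula, the sum of unit masses on a full-rank lattice has a uniformly discrete support and a uniformly discrete spectrum. J.C.\,Lagarias \cite[Problem 4.1]{La} asked whether these two properties force the support into finitely many shifts of a lattice. The basic result on this problem is due to N.\,Lev and A.\,Olevskii.

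\begin{ThL}[\cite{LO1}]
Let $\mu$ and $\hat\mu$ be measures with uniformly discrete supports. If $p=1$, or if one of the two measures is positive, then $\La$ lies in a finite union of shifts of one full-rank lattice.
\end{ThL}

For $p=1$ it suffices that the spectrum have bounded density \cite{LO2}. S.Yu.\,Favorov \cite{F1} found a signed measure in the plane that needs two incommensurable lattices, so in general one can only hope for shifts of {\it several} lattices. This conclusion was obtained by A.\,C\'ordoba \cite{C} and Favorov \cite{F1,F2} for masses bounded away from zero, under growth conditions on the measure $\hat\mu$.

It is asked in \cite{LO2} how discrete the spectrum can be when the support is uniformly discrete and non-periodic. P.\,Kurasov and P.\,Sarnak \cite{KS} showed that it can be locally finite. Measures of this kind with unit or positive integer masses have now been characterized \cite{AK,W}. In all these results $\hat\mu$ is a pure point measure. We dispense with this assumption and ask only that the spectrum leave some room empty.

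\begin{de}
A set $S\subset\R^p$ is {\rm porous along} a linear subspace $V$, if there are $r,R>0$ such that for every $\xi\in\R^p$
$$
B(\xi+v,r)\cap S=\emptyset\quad\text{for some } v\in V\cap B(0,R).
$$
A set $P\subset\R^p$ is {\rm $m$-periodic}, if $P+\G=P$ for a discrete subgroup $\G\subset\R^p$ of rank $m$.
\end{de}

The first term is borrowed from the fractal uncertainty principle (see \cite{Co}), but here it refers to one scale only. The numbers $r,R$ may depend on $V$, and $r/R$ may be as small as we like. So a porous spectrum may fill an arbitrarily large proportion of the space. Our main result is the following.

\begin{Th}\label{T1}
Let the support $\La$ of $\mu$ have bounded density, and let $1\le m\le p$. If the spectrum of $\mu$ is porous along every subspace of dimension $p-m+1$, then $\La$ is covered by finitely many $m$-periodic sets of bounded density.

In particular, if the spectrum is porous along every line, then $\La$ is covered by finitely many shifts of full-rank lattices.
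\end{Th}

Three examples show the limits of such a statement.

{\it The gaps must have a fixed size.} The measure on $\R$ constructed in \cite{KS} has a uniformly discrete support and a locally finite spectrum. Its support meets each arithmetic progression in a finite set.

{\it The number $m$ of periods is the best possible.} Let $m<p$, and let $Y\subset\R^{p-m}$ be uniformly discrete, relatively dense and linearly independent over $\Q$. Put unit masses on $\La=\Z^m\times Y$. The spectrum lies in $\Z^m\times\R^{p-m}$, which is porous along each subspace of dimension $p-m+1$. In an $(m+1)$-periodic set of bounded density only $O(R^{p-m-1})$ cosets meet $B(0,R)$. The projection of each coset to $\R^{p-m}$ contains at most $m+2$ points of $Y$. So this set covers only $O(R^{p-1})$ points of $\La\cap B(0,R)$.

{\it The density of the support cannot be allowed to grow.} Take a Schwartz function $h$ on $\R$ with $h(0)=1$ and $\supp\hat h\subset[-1/4,1/4]$. It is nonzero at infinitely many integers. Let $y_j\in(0,1)$ have irrational differences, and put
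$$
\mu=\sum_{j\ge1}c_j\sum_{n\in\Z}(-1)^nh(n)\prod_{|i|\le L_j}(n-i)\ \delta_{n+y_j},
$$
where $c_j>0$ are so small that $\mu$ is finite. The spectrum lies in $\Z+[1/4,3/4]$, and finitely many progressions do not cover $\La$. If $L_j\to\infty$ fast enough, then $R^{-1}\#(\La\cap[-R,R])$ grows as slowly as we please.
\medskip

The proof of Theorem \ref{T1} transfers the gaps to a torus of finite dimension, and there applies a gap theorem for multiple Fourier series. We begin with the latter. Let $\T^k=\R^k/\Z^k$. For $\psi\in C^\infty(\T^k)$ put
$$
\check\psi(x)=\int_{\T^k}\psi(\theta)e^{2\pi i\ip\theta x}d\theta,\qquad x\in\Z^k.
$$
We say that a function $u:\Z^k\to\C$ of polynomial growth {\it has the gap} $U$, where $U\subset\T^k$ is open, if $\sum_x u(x)\check\psi(x)=0$ for all $\psi\in C_c^\infty(U)$. On $\Z^k$ we use the norm $|x|=\max_i|x_i|$, and we write $Q_L=\{x\in\Z^k:|x|\le L\}$ for $L\ge2$.

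\begin{Th}\label{T2}
For every nonempty open set $U\subset\T^k$ there are $c>0$ and a finite family $\cG$ of nonzero subgroups of $\Z^k$ with the following property. If $u$ has the gap $U$ and $u(0)\ne0$, then for each sufficiently large $L$ some $\G\in\cG$ satisfies
$$
\#\{x\in\G:\ 0<|x|\le L,\ u(x)\neq0\}>cL^{\rk\G}.
$$
\end{Th}

For $k=1$ this is a classical fact of the Fabry--P\'olya type (see \cite{Le}). As in \cite[Section 4]{LO1}, we test $u$ against a function with a small spectrum that vanishes on a large finite part of the support. For $k>1$ this part may have about $L^k$ points, while the degree available to us is only $\e L$. Propositions \ref{P1}--\ref{P4} deal with this difficulty.

\begin{de}
Given $L$, let $\|q\|$ be the maximum of $|q|$ on $[-L,L]^k$. A polynomial $q$ has {\rm size} at most $M$, if $\deg q\le M$ and $\|q\|\le e^M$. A set $X\subset Q_L\setminus\{0\}$ is {\rm $M$-removable}, if some polynomial of size at most $M$ vanishes on $X$ and equals $1$ at the origin.
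\end{de}

Bounds for the size add when polynomials are multiplied. For a function $u$ on $Q_L$ put
$$
[u]_M=\max\Big\{\Big|\sum_xu(x)q(x)\Big|:\ \deg q\le M,\ \|q\|\le1\Big\}.
$$
This seminorm increases with $M$, and
\begin{equation}\label{1}
[u]_M\le\sum_x|u(x)|,\qquad [qu]_M\le\|q\|\,[u]_{M+\deg q}.
\end{equation}
By the Hahn--Banach theorem, $X$ is $M$-removable if and only if
\begin{equation}\label{2}
|u(0)|\le e^M[u]_M\quad\text{for all $u$ supported on }X\cup\{0\}.
\end{equation}

The first proposition rests on the fact that a nonzero integer determinant is at least $1$ in modulus. This device is familiar from transcendence theory and from \cite{BP}.

\begin{Pro}\label{P1}
Let $\ell\le L$ be a prime. Suppose that a set $Y\subset Q_L$ of $n$ points meets at least $0.95n$ classes of $\Z^k/\ell\Z^k$. Put $M=C_1\ell\log(2L/\ell)$, where $C_1=C_1(k)$ is large enough. Then every function $u$ supported on $Y$ satisfies $|u(y)|\le e^M[u]_M$ at all but at most $n/5$ points $y\in Y$.
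\end{Pro}

{\bf Proof}. The polynomial $b(t)=(t-1)\cdots(t-\ell+1)/(\ell-1)!$ takes integer values on $\Z$, and $\ell$ divides $b(t)$ exactly when it does not divide $t$. Choose points $y^1,\dots,y^r\in Y$, $r\ge0.95n$, in different classes, and put $b_j(z)=\prod_{i=1}^k b(z_i-y^j_i)$. Then $\deg b_j\le k\ell$ and $\|b_j\|\le A=(6eL/\ell)^{k\ell}$.

Consider the integer $r\times n$ matrix $B=(b_j(y))$. Modulo $\ell$, its columns $y^1,\dots,y^r$ form an invertible diagonal matrix. Hence $\det BB^T\ge1$. The $r$ singular values of $B$ do not exceed $D=nA$, and their product is at least $1$. So at most $r/20$ of them are less than $D^{-19}$. The real right singular vectors of the other singular values span a subspace $E\subset\C^Y$. It has codimension at most $n/10$ and is invariant under complex conjugation.

Every $f\in E$ is the restriction to $Y$ of a polynomial $\sum c_jb_j$ with $\|c\|_2\le D^{19}\|f\|_2$. The norm of this polynomial is at most $D^{20}\|f\|_2$. Therefore
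\begin{equation}\label{3}
\Big|\sum_{y\in Y}u(y)f(y)h(y)\Big|\le\tau\|f\|_2\|h\|_2\quad(f,h\in E),\qquad \tau=D^{40}[u]_{2k\ell}.
\end{equation}
Suppose that $|u|>\tau$ at more than $n/5$ points. Counting dimensions, we find $f\neq0$ supported on these points such that $f\in E$ and $uf\in E$. Then \eqref{3} with $h=\overline{uf}$ gives $\|uf\|_2\le\tau\|f\|_2$, which is false. Finally, $n\le(3L)^k$, so $2k\ell$ and $40\log D$ are at most $M$. \qed
\medskip

To find a suitable prime we use Schnirelmann's sieve estimate. We also use Chebyshev's bound, which gives at least $cP/\log P$ primes in $(P,2P]$.

\begin{ThS}[{see \cite[Chapter 7]{N}}]
The equation $\ell_1+\ell_2=\ell_3+\ell_4$ has $O(P^3/\log^4P)$ solutions in primes not exceeding $2P$.
\end{ThS}

Let $\Pi$ be the set of primes in $(P,2P]$, $P\ge2$. For a finite set $A\subset\Z$ put $F_A(t)=\sum_{a\in A}e^{2\pi iat}$. Since $|F_A|\le\#A$ and $\int_0^1|F_A|^2=\#A$, H\"older's inequality gives
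$$
\sum_{\ell\in\Pi}\#\big(A\cap(A+\ell)\big)=\int_0^1|F_A|^2F_\Pi\,dt\le(\#A)^{5/4}\Big(\int_0^1|F_\Pi|^4dt\Big)^{1/4}.
$$
Consequently, with an absolute constant $C_2$,
\begin{equation}\label{4}
\frac1{\#\Pi}\sum_{\ell\in\Pi}\#\big(A\cap(A+\ell)\big)\le C_2\,\#A\,\Big(\frac{\#A}P\Big)^{1/4}.
\end{equation}

\begin{Pro}\label{P2}
For $k\ge1$ and $0<\sigma<1$ there are $\beta>0$ and $C$ with the following property. Let $X\subset Q_L$ be disjoint from all the hyperplanes
\begin{equation}\label{5}
\ip az=0,\qquad a\in\Z^k,\quad 0<|a|\le L^\sigma,
\end{equation}
and let $\rho=\#X/L^k$. Then $X$ is $CL\rho^\beta$-removable.
\end{Pro}

{\bf Proof}. We may assume that $X\ne\emptyset$. Let $k=1$ and $n=\#X$. Since $\prod_{x\in X}|x|\ge n!/2^n$, the polynomial $\prod_{x\in X}(1-z/x)$ has size at most $n\log(4eL/n)$. So we can take $\beta=1/2$.

Let $k\ge2$, and let $\beta',C'$ be the constants for $k-1$ and $\sigma/2$. Choose $\alpha>0$ such that
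$$
k\alpha\le\sigma/8,\qquad (4k+5)\alpha\le1/2,\qquad (k+2)\alpha\le\beta'/4,
$$
and put $\beta=\alpha/2$. Below $\rho_0>0$ is small in terms of $k,\sigma,\alpha,C'$, and $C$ is large in terms of $\rho_0$.

Two cases are immediate. A product of $k$ polynomials of one variable shows that the whole set $Q_L\setminus\{0\}$ is $O(L)$-removable. This settles the case $\rho\ge\rho_0$. If $\#X\le\sqrt L$, we take one factor $1-z_i/x_i$ for each $x\in X$. The product has size at most $\sqrt L\log 2L$, which is $O(L\rho^\beta)$ because $\rho\ge L^{-k}$.

Now let $\#X>\sqrt L$ and $\rho<\rho_0$, and argue by induction on $\#X$. Put $H=\rho^{-\alpha}$. Then $H\le L^{\sigma/8}$, and both $H$ and $L$ are as large as we wish.

First we remove the points that lie on crowded lines. For $w\in\Z^k$, $0<|w|\le2H$, call a coset of $\Z w$ {\it crowded} if it contains more than $h=L/H^{4k+5}$ points of $X$. Fix $i$ with $w_i\ne0$. The map
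$$
\pi_w(z)=(w_iz_\nu-w_\nu z_i)_{\nu\ne i}
$$
is constant on the cosets of $\Z w$ and sends $[-L,L]^k$ into $[-L',L']^{k-1}$, where $L'=4HL$. Let $X_w\subset\Z^{k-1}$ be the image of the crowded cosets of $\Z w$. Then
$$
\#X_w\le\#X/h=\rho H^{4k+5}L^{k-1}\le\rho^{1/2}(L')^{k-1}.
$$
If $a'\in\Z^{k-1}$ and $0<|a'|\le(L')^{\sigma/2}$, then $\ip{a'}{\pi_wz}=\ip az$ with $a\in\Z^k$ and $0<|a|\le2kH|a'|\le L^\sigma$. So the assertion for $k-1$ applies to $X_w$ at the scale $L'$. We compose the resulting polynomial with $\pi_w$ and multiply over all $w$. This gives a polynomial $q_1$ that vanishes on all crowded cosets, equals $1$ at the origin, and has size at most
$$
(5H)^k\cdot4C'HL\rho^{\beta'/2}\le L/H.
$$

Let $X_1$ consist of the points of $X$ that lie in no crowded coset, and let $P=L/H$. Two distinct points of $X_1$ that are congruent modulo $\ell\in\Pi$ differ by $\ell w$ with $0<|w|\le2H$. Identify each coset of $\Z w$ with $\Z$, and apply \eqref{4} to its intersection $A$ with $X_1$. Here $\#A/P\le h/P=H^{-4k-4}$. Summing over the cosets and over $w$, we see that the mean number of congruent pairs is at most $5^kC_2\,\#X_1/H$. So for some $\ell\in\Pi$ the set $X_1$ meets at least $0.99\,\#X_1$ classes modulo $\ell$.

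Let us check \eqref{2}. Take $u$ supported on $X\cup\{0\}$. Then $u_1=q_1u$ is supported on $Y=X_1\cup\{0\}$, and $u_1(0)=u(0)$. Put $M_1=2C_1P\log2H$. If $\#X_1\le\#X/2$, let $u_2=u_1$. Otherwise $Y$ is large and satisfies the assumption of Proposition \ref{P1}. In this case we obtain $u_2$ from $u_1$ by replacing with zero all values $u_1(y)$, $y\neq0$, of modulus at most $e^{M_1}[u_1]_{M_1}$.

In both cases $u_2$ is supported on $X_2\cup\{0\}$, where $X_2\subset X$ and $\#X_2\le\#X/2$. By induction, $X_2$ is $M_2$-removable with $M_2=CL(\rho/2)^\beta$. Using \eqref{1} and \eqref{2}, we get
\begin{align*}
|u(0)|\le e^{M_2}[u_2]_{M_2}&\le e^{M_2}\big([u_1]_{M_2}+\#X\,e^{M_1}[u_1]_{M_1}\big)\\
&\le(1+\#X)\,e^{M_1+M_2+P}\,[u]_{M_1+M_2+P}.
\end{align*}
For small $\rho_0$ we have $M_1+P+\log(1+\#X)\le LH^{-1/2}=L\rho^\beta$. So $X$ is $(2^{-\beta}C+1)L\rho^\beta$-removable. It remains to take $C\ge(1-2^{-\beta})^{-1}$. \qed
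\medskip

Next we allow $X$ to meet the hyperplanes \eqref{5}.

\begin{Pro}\label{P3}
For $k\ge1$ and $\e>0$ there is $\delta>0$ such that, for all large $L$, every set $X\subset Q_L\setminus\{0\}$ with at most $\delta L$ points on each line is $\e L$-removable.
\end{Pro}

{\bf Proof}. For $k=1$ this follows from Proposition \ref{P2}. Let $k\ge2$, and let $\cH$ be the family \eqref{5} with $\sigma=1/(2k)$. It has at most $3^k\sqrt L$ members. We have $\#X\le\delta L(3L)^{k-1}$. So for small $\delta$ the part of $X$ outside these hyperplanes is $\e L/2$-removable by Proposition \ref{P2}. Let $Y$ consist of the other points of $X$ and the origin.

For $y\in Y$ choose $W\in\cH$ containing $y$. Deleting a suitable coordinate maps $W$ isomorphically onto $\R^{k-1}$. Apply the assertion for $k-1$, with $\e'=\e/(7k)$ and the scale $2L$, to the image of $((Y\cap W)-y)\setminus\{0\}$. If $\delta$ is small, we get a polynomial of size at most $2\e'L$ that equals $1$ at $y$ and vanishes at the other points of $Y\cap W$. Multiply it by the factors $\ip az/\ip ay$ for all hyperplanes of $\cH$ that miss $y$. For large $L$ the product $f_y$ has size at most $3\e'L$, and $f_y(y)=1$.

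Let $S(y)$ be the intersection of the members of $\cH$ containing $y$. Suppose that $f_y(y')\ne0$ for some $y'\in Y\setminus\{y\}$. Then each member of $\cH$ through $y'$ passes through $y$, so $S(y')\supset S(y)$. Moreover $y'\notin W$, so the inclusion is strict. The dimensions of these subspaces lie between $0$ and $k-1$. Therefore the matrix $F=(f_y(y'))_{y,y'\in Y}$ has the form $I+T$ with $T^k=0$. The entries of $F^{-1}=\sum_{j<k}(-T)^j$ do not exceed $k(\#Y\,e^{3\e'L})^{k-1}$ in modulus.

The polynomial $\sum_y(F^{-1})_{0y}f_y$ equals $1$ at the origin and vanishes on the rest of $Y$. Its size is at most $3k\e'L+O(\log L)\le\e L/2$. \qed

\begin{Pro}\label{P4}
For $k\ge1$ and $\e>0$ there are $c>0$ and a finite family $\cG$ of nonzero subgroups of $\Z^k$ such that, for all large $L$, every set $X\subset Q_L\setminus\{0\}$ with
$$
\#(X\cap\G)\le cL^{\rk\G}\qquad\text{for all }\G\in\cG
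$$
is $\e L$-removable.
\end{Pro}

{\bf Proof}. For $k=1$ this is Proposition \ref{P3}. Let $k\ge2$, and take $\delta\le1$ from that proposition for $\e/2$. Call a line {\it full} if it contains more than $\delta L$ points of $X$. For large $L$ the direction of a full line belongs to the finite set $D$ of primitive vectors $v\in\Z^k$ with $|v|\le4/\delta$. For each $v\in D$ fix a homomorphism $\pi_v$ of $\Z^k$ onto $\Z^{k-1}$ with the kernel $\Z v$. Choose $A\ge1$ so that all the linear maps $\pi_v$ send $[-1,1]^k$ into $[-A,A]^{k-1}$. Let $c',\cG'$ correspond to $k-1$ and $\e/(2A\,\#D)$. Put
$$
c=\delta\min\{1,c'\},\qquad \cG=\{\Z v:\,v\in D\}\cup\{\pi_v^{-1}\G':\,v\in D,\ \G'\in\cG'\}.
$$

Let $X_v$ be the image under $\pi_v$ of the full lines with the direction $v$. The line $\R v$ is not full, so $0\notin X_v$. For $\G'\in\cG'$ we have
$$
\delta L\cdot\#(X_v\cap\G')\le\#(X\cap\pi_v^{-1}\G')\le\delta c'L^{\rk\G'+1}.
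$$
So the assertion for $k-1$ applies to $X_v$ at the scale $AL$. Composing with $\pi_v$ and multiplying over $v\in D$, we see that the points of $X$ on full lines form an $\e L/2$-removable set. The same is true for the remaining points by Proposition \ref{P3}. \qed
\medskip

{\bf Proof of Theorem \ref{T2}}. After multiplying $u$ by a character we may assume that $U\supset[-a,a]^k$, where $0<a<1/2$. By Proposition \ref{P4} with $\e=a/4$, it suffices to show that the set $\{x\in Q_L\setminus\{0\}:u(x)\ne0\}$ is not $\e L$-removable when $L$ is large.

Suppose that a polynomial $q$ removes it. Let $n$ be the integer part of $aL$, and put
$$
g(x)=\prod_{i=1}^k\Big(\frac{\sin(4x_i/L)}{4x_i/L}\Big)^n.
$$
If $t=|x|/L>1$, then $|g(x)|\le(4t)^{-n}$. Bernstein's bound for the growth of a polynomial outside a segment, applied on the line $\R x$, gives $|q(x)|\le e^{\e L}(2t)^{\e L}$. Therefore, when $aL\ge4$,
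\begin{equation}\label{6}
|q(x)g(x)|\le4\cdot2^{-aL}\,(|x|/L)^{-aL/2},\qquad |x|>L.
\end{equation}
In particular, $\sum|uqg|<\infty$ for large $L$.

The function $qg$ is the Fourier transform of a distribution supported in $[-2a/\pi,2a/\pi]^k$. The convolutions of this distribution with a smooth approximate identity belong to $C_c^\infty(U)$. Passing to the limit, we obtain $\sum_xu(x)q(x)g(x)=0$. Hence
$$
u(0)=-\sum_{|x|>L}u(x)q(x)g(x).
$$
By \eqref{6}, the right side tends to zero as $L\to\infty$, uniformly in $q$. This contradicts $u(0)\neq0$. \qed
\bigskip

We return to the measure $\mu$. Every finitely generated subgroup $G\subset\R^p$ is isomorphic to some $\Z^k$, where $k$ may exceed $p$. We give $G$ the discrete topology and fix a basis in it. Then its dual group $\hat G$ is $\T^k$, and we can speak of polynomials on $G$ and of gaps of functions on $G$. For a subgroup $\G\subset\R^p$ we denote by $\Q\G$ its rational span and by $\G^\perp$ the orthogonal complement of its real span.

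The next proposition uses the Bohr compactification, as do the proofs in \cite{C,F1}. There it carries an idempotent measure. Here we need only its topology.

\begin{Pro}\label{P5}
Let $G\subset\R^p$ be a finitely generated group. Let $\G_1,\dots,\G_N$ be discrete subgroups of $\R^p$ such that $\G_j=G\cap\Q\G_j$ and the spectrum of $\mu$ is porous along each $\G_j^\perp$. Then there are a finitely generated group $G'\ne\{0\}$ with $G\subset G'\subset\R^p$, a bounded function $f$ on $G'$, and a nonempty open set $U\subset\hat{G'}$ such that

{\rm(i)} $f(0)=1$, and $f=0$ at all other points of $\G_1\cup\dots\cup\G_N$;

{\rm(ii)} for every $x\in\R^p$ the function $g\mapsto f(g)\mu(x+g)$ on $G'$ has the gap $U$.
\end{Pro}

{\bf Proof}. Let $\hR$ be the compact group of all characters of $\R^p$, continuous or not, with the topology of pointwise convergence. The characters $e_\xi(x)=e^{-2\pi i\ip\xi x}$, $\xi\in\R^p$, are dense in $\hR$. Denote by $\Omega_r$ the set of $\chi\in\hR$ such that
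\begin{equation}\label{7}
\sum_{\lambda\in\La}\chi(\lambda)\mu(\lambda)\hat\varphi(\lambda)=0\qquad\text{for all }\varphi\in C_c^\infty(B(0,r)).
\end{equation}
The series converges uniformly in $\chi$, so $\Omega_r$ is closed. We have $e_\xi\in\Omega_r$ exactly when $B(\xi,r)$ misses the spectrum. Also $e_y\Omega_{2r}\subset\Omega_r$ for $y\in B(0,r)$.

Choose $r$ so that the porosity condition holds with the radius $3r$ along all $\G_j^\perp$. Let $\G$ be one of the groups $\G_j$. We claim that each character $\gamma$ of $\G$ is the restriction of an interior point of $\Omega_r$.

By porosity, there is a finite set $F\subset\G^\perp$ such that the closed sets $e_w\Omega_{2r}$, $w\in F$, cover all the characters $e_\xi$. Hence they cover $\hR$. In particular, they cover the nonempty compact set $\hR_\gamma=\{\chi:\chi|_\G=\gamma\}$, and so one of them contains a nonempty relatively open part of $\hR_\gamma$. Multiplication by $e_w$ preserves $\hR_\gamma$. Therefore $\Omega_{2r}$ itself contains a relative neighborhood of some point $\chi_0\in\hR_\gamma$.

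Since $\G$ is discrete, its basis is linearly independent over $\R$. So for $\chi\in\hR$ close to $\chi_0$ there is a small vector $y$, depending continuously on $\chi$ and equal to zero at $\chi_0$, such that $\chi e_{-y}\in\hR_\gamma$. If $\chi$ is close enough to $\chi_0$, then $\chi e_{-y}\in\Omega_{2r}$, whence $\chi\in\Omega_r$. The claim is proved.

The restriction maps $\hR\to\hat\G_j$ are open, and the groups $\hat\G_j$ are compact. So $\Omega_r$ contains finitely many basic open sets whose images cover each $\hat\G_j$. These sets are described by the values of $\chi$ at finitely many points. Let $G'$ be generated by these points, by $G$, and by some nonzero vector. We obtain an open set $O\subset\hat{G'}$ that is mapped onto each $\hat\G_j$, and such that $\chi\in\Omega_r$ whenever $\chi|_{G'}\in O$.

Take $\psi\in C_c^\infty(O)$ and $x\in\R^p$. Multiply \eqref{7} by $\overline{\chi(x)}\psi(\chi|_{G'})$ and integrate over $\hR$ with respect to the Haar measure. The terms with $\lambda-x\notin G'$ disappear, and we get
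$$
\sum_{g\in G'}\mu(x+g)\check\psi(g)\hat\varphi(x+g)=0.
$$
The function $g\mapsto\mu(x+g)$ has polynomial growth on $G'$, and $\check\psi$ decreases rapidly. Let $\varphi$ run through an approximate identity. We conclude that $g\mapsto\mu(x+g)$ has the gap $O$.

Put $\cA=\{\check\psi:\psi\in C_c^\infty(O)\}$. Every $f=\check\psi\in\cA$ satisfies (ii) with a neighborhood $U$ of zero so small that $\supp\psi+U\subset O$. It remains to find $f\in\cA$ with the property (i).

The space $\cA$ is invariant under multiplication by polynomials. Moreover, every rapidly decreasing function $h$ on $\G_j$ extends to an element of $\cA$. Indeed, let $\pi:\hat{G'}\to\hat\G_j$ be the restriction map. Since $\pi(O)=\hat\G_j$, there is a function $\psi_0\ge0$ in $C_c^\infty(O)$ whose mean values over the fibers of $\pi$ form a strictly positive smooth function $\omega$ on $\hat\G_j$. Write $h=\check\eta$ with $\eta\in C^\infty(\hat\G_j)$. Then $\psi=\psi_0\cdot((\eta/\omega)\circ\pi)$ gives the extension.

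So there is $f_1\in\cA$ that coincides on $\G_1$ with the indicator ${\bf 1}_0$ of the origin. Suppose that $f_{j-1}\in\cA$ coincides with ${\bf 1}_0$ on $\G_1\cup\dots\cup\G_{j-1}$. Each group $G'\cap\Q\G_i$ is the zero set in $G'$ of a quadratic form with integer coefficients. Let $q$ be the product of these forms over $i<j$. Since $\G_j\subset G$, the zeros of $q$ on $\G_j$ lie in $\bigcup_{i<j}\G_i$, where ${\bf 1}_0-f_{j-1}$ vanishes. At all other points $|q|\ge1$. Hence ${\bf 1}_0-f_{j-1}=qh$ on $\G_j$ with a rapidly decreasing $h$. Extend $h$ to an element of $\cA$ and put $f_j=f_{j-1}+qh$. Then $f_j={\bf 1}_0$ on $\G_1\cup\dots\cup\G_j$, and $f=f_N$ is the required function. \qed
\medskip

{\bf Proof of Theorem \ref{T1}}. We add the periods one at a time. Suppose that $0\le s<m$ and
$$
\La\subset P_1\cup\dots\cup P_N,\qquad P_j+\G_j=P_j,
$$
where the sets $P_j$ have bounded density and the groups $\G_j$ are discrete of rank $s$. For $s=0$ this holds with $P_1=\La$ and $\G_1=\{0\}$. We shall construct such a covering with $s+1$ in place of $s$. Since $\dim\G_j^\perp\ge p-m+1$, the spectrum is porous along each $\G_j^\perp$.

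Define finitely generated groups $G_0\subset G_1\subset\dots$, starting from $G_0=\G_1+\dots+\G_N$. Given $G_t$, put $\G_j^t=G_t\cap\Q\G_j$. This group contains $\G_j$ with finite index, so it is discrete. Proposition \ref{P5}, applied to $G_t$ and $\G_1^t,\dots,\G_N^t$, gives a group $G_{t+1}$, a function $f_t$ and an open set $U_t$. Theorem \ref{T2}, applied to $U_t$, gives a number $c_t>0$ and a finite family $\cG_t$ of subgroups of $G_{t+1}$.

By bounded density, there is $K$ such that every shift of the real span of $\G_j$ contains at most $K$ of the cosets of $\G_j$ that make up $P_j$. Fix $x\in\La$. The sets $P_j\cap(x+\G_j^t)$ are unions of such cosets and increase with $t$. Therefore for some $t\le NK$
\begin{equation}\label{8}
P_j\cap(x+\G_j^{t+1})=P_j\cap(x+\G_j^t),\qquad j=1,\dots,N.
\end{equation}

Apply Theorem \ref{T2} to $u(g)=f_t(g)\mu(x+g)$. For each large $L$ we obtain a group $\G\in\cG_t$, an index $j$, and more than $(c_t/N)L^{\rk\G}$ elements $g\in\G$ such that
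\begin{equation}\label{9}
x+g\in P_j,\qquad g\notin\G_j^t,
\end{equation}
and the coordinates of $g$ in $G_{t+1}$ do not exceed $L$ in modulus. The group $\G$ is not contained in $\Q\G_j$. Otherwise we would have $\G\subset\G_j^{t+1}$, and \eqref{9} would contradict \eqref{8}. So the rank $d$ of the group $\Delta=\G+\G_j$ is at least $s+1$.

Choose $d-\rk\G$ elements of $\G_j$ that are linearly independent over $\Q$ modulo $\Q\G$. Add their combinations with integer coefficients from $[0,L]$ to the points $x+g$ in \eqref{9}. The resulting points are distinct and belong to $P_j$. Hence
\begin{equation}\label{10}
\#\big(P_j\cap(x+\Delta)\cap B(x,CL)\big)\ge cL^d.
\end{equation}
Since $t\le NK$, the pair $(j,\Delta)$ comes from a finite list, and neither this list nor the constants $c,C>0$ depend on $x$ and $L$.

The set $\La$ is countable. By the diagonal process we find a sequence $L_n\to\infty$ such that for each $x\in\La$ one pair $(j,\Delta)$ satisfies \eqref{10} with $L=L_n$ for all large $n$. This splits $\La$ into finitely many classes. Let $\La'$ be a nonempty class with the pair $(j,\Delta)$. It suffices to show that $\Delta$ is discrete and that $\La'+\Delta$ has bounded density. Then this set is invariant under a discrete subgroup of $\Delta$ of rank $s+1$, as required.

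Let $W$ be the real span of $\Delta$. Since $P_j$ has bounded density, there is $C'$ such that
\begin{equation}\label{11}
\#\{z\in P_j\cap B(y,2CL):\ \operatorname{dist}(z,y+W)\le1\}\le C'L^{\dim W}
\end{equation}
for all $y\in\R^p$ and $L\ge1$. We have $\dim W\le d$, and comparison of \eqref{10} with \eqref{11} gives $\dim W=d$. So $\Delta$ is discrete.

Suppose that a ball $B(y,1)$ meets $\nu$ different cosets $x_i+\Delta$ with $x_i\in\La'$. These cosets lie within distance $1$ of $y+W$. For large $n$, inequality \eqref{10} with $L=L_n$ holds for all $x_i$ at once, and $B(x_i,CL_n)\subset B(y,2CL_n)$. Then \eqref{11} gives $\nu\le C'/c$. So $\La'+\Delta$ has bounded density, and the induction step is complete.

For the last assertion of the theorem, note that a $p$-periodic set of bounded density is a finite union of shifts of a full-rank lattice. \qed
\medskip

{\bf Remark}. Porosity was used only to cover a dense subset of $\hR$. So it is enough to require it for $\xi$ in a set that contains balls of arbitrarily large radius. We do not know whether, for $m=1$, equal gaps of positive upper density would suffice.
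\medskip

On the line, Theorem \ref{T1} takes the following form.

\begin{Cor}
Let the support of a measure $\mu$ on $\R$ have bounded density. Suppose that for some $r,R>0$ every interval of length $R$ contains an interval of length $r$ on which $\hat\mu$ vanishes. Then the support is covered by finitely many arithmetic progressions.
\end{Cor}

Finally, we return to Lagarias' conjecture.

\begin{Cor}
Let the support of a measure $\mu$ on $\R^p$ have bounded density. Suppose that one of the following conditions holds:

{\rm(a)} the spectrum has bounded density;

{\rm(b)} the spectrum lies in $S+B(0,\e)$, where the distances between the points of $S$ are at least $\gamma$, and $\e<\gamma/2$.

\noindent Then the support is covered by finitely many shifts of full-rank lattices.
\end{Cor}

{\bf Proof}. We check that the spectrum is porous along every line. In case (a) there is $K$ such that at most $K$ points of the spectrum lie within distance $1$ of any unit segment. Their projections leave free a subinterval of length $1/(K+1)$. The ball of radius $1/(2K+2)$ about its midpoint misses the spectrum.

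In case (b) the open balls $B(s,\gamma/2)$, $s\in S$, are disjoint, so they cannot cover a closed segment of length $\gamma$. The ball of radius $\gamma/2-\e$ about an uncovered point misses the spectrum. \qed
\medskip

If $\mu$ and $\hat\mu$ are complex measures with uniformly discrete supports, then the corollary applies to both of them. So the support and the spectrum each lie in a finite union of shifts of full-rank lattices. By the example in \cite{F1}, these lattices cannot in general be replaced by a single one.

\end{document}
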